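\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\SN}{{\mathbb S}^{N-1}}
\newcommand{\Ha}{{\mathcal H}}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{{\mathbf A}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newenvironment{pf}{\noindent{\sc Proof}.\enspace}{\hfill\qed\medskip}
\newenvironment{pfn}[1]{\noindent{\bf Proof of {#1}.\enspace}}{\hfill\qed\medskip}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\begin{document}

\title[Singular sets and Almgren's frequency]{On the size of singular sets in terms of Almgren's frequency: Lin's conjecture for elliptic equations with analytic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}


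\begin{abstract}
\noindent We prove that the $(N-2)$-dimensional measure of the singular set of a harmonic function is bounded by a constant times the square of its Almgren frequency, as conjectured by F.-H. Lin. The sharp quadratic bound holds for all second order elliptic equations with analytic coefficients and real principal part, and also for the volume of tubular neighborhoods. Applications are given to Laplace eigenfunctions and to singular electromagnetic potentials.
\end{abstract}

\maketitle

\section{Introduction and main results}

The local behavior of solutions to second order elliptic equations is governed by Almgren's frequency, both at regular points of the coefficients and at their singularities. For a harmonic function $u$ in the unit ball of $\R^N$, the frequency
\[
\mathcal N_u(r)=\frac{r\int_{B_r}|\nabla u|^2\,dx}{\int_{\partial B_r}|u|^2\,dS}
\]
is nondecreasing, and its limit as $r\to0^+$ is the vanishing order of $u$ at the origin; see \cite{almgren} and, for variable coefficients, \cite{GL}. Felli, Ferrero and Terracini \cite{FFT,FFTnote} developed this approach for perturbations of the operator
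\[
\mathcal L_{\A,a}=\bigg(-i\nabla+\frac{\A(x/|x|)}{|x|}\bigg)^{\!2}-\frac{a(x/|x|)}{|x|^2},
\]
and showed that the limit of a suitable frequency is the exponent of the leading term of a solution at the pole.

Such results describe a solution near one given point. The present paper is concerned with how many points of high vanishing order a solution of given frequency can have, that is, with the size of the singular and critical sets
\[
\mathcal S(u)=\{x:u(x)=0,\ \nabla u(x)=0\},\qquad \mathcal C(u)=\{x:\nabla u(x)=0\}.
\]
In 1991 Lin \cite{Lin} conjectured that
\begin{equation}\label{eq:lin}
\Ha^{N-2}(\mathcal S(u)\cap B_{1/2})\leq C\,\mathcal N_u(1)^2 .
\end{equation}
The version for critical sets of harmonic functions is stated as Conjecture 1 by Logunov and Malinnikova in \cite{LM}. The exponent $2$ cannot be lowered if $N\geq3$, as the harmonic functions $\sin(kx_1)\sin(kx_2)e^{\sqrt2kx_3}$ show.

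Local finiteness of the measure of these sets was proved for smooth coefficients in \cite{HHL,HHN}. Following the quantitative stratification of \cite{CNV}, Naber and Valtorta \cite{NV} showed, for Lipschitz coefficients, that their $r$-neighborhoods have volume at most $C^{\Lambda^2}r^2$ when the frequency is at most $\Lambda$. To our knowledge this is the best available bound for $N\geq3$, even for harmonic functions. Related results on propagation of smallness for gradients are contained in \cite{LM,FG}. For eigenfunctions on surfaces, the sharp bound on the number of singular points is due to Donnelly and Fefferman \cite{DF2} and to Dong \cite{Dong}.

For nodal sets and analytic coefficients, the sharp linear bound follows from counting zeros of a holomorphic function on lines \cite{DF,Lin}. This argument has no counterpart in codimension two: by an example of Cornalba and Shiffman \cite{CS}, the number of common zeros of two holomorphic functions is not controlled by their growth.

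The purposes of this paper are the following:
\begin{itemize}
\item[-] to prove \eqref{eq:lin} in every dimension, for harmonic functions and for equations with analytic coefficients,
\item[-] to replace, for such equations, the constant $C^{\Lambda^2}$ in the volume estimate of \cite{NV} by the optimal one $C\Lambda^2$,
\item[-] to deduce quadratic bounds for Laplace eigenfunctions and for solutions near the pole of $\mathcal L_{\A,a}$.
\end{itemize}

Let $\Omega\subset\R^N$, $N\geq3$, be open and connected. We consider complex valued solutions to
\begin{equation}\label{eq:u}
\sum_{j,l=1}^Ng_{jl}(x)\,\partial_j\partial_lu+\sum_{j=1}^Nb_j(x)\,\partial_ju+q(x)\,u=0\quad\text{in }\Omega,
\end{equation}
where $g=(g_{jl})$ is real and symmetric, while $b_j$ and $q$ may be complex. We assume that, for some $\kappa\geq1$,
\begin{align}
&g(x)\xi\cdot\xi\geq\kappa^{-1}|\xi|^2\quad\text{for all }x\in\Omega,\ \xi\in\R^N&&\text{\bf (ellipticity)}\tag{\bf H.1}\label{H1}\\[4pt]
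&\begin{array}{@{}l}g_{jl},\,b_j,\,q\text{ are holomorphic and bounded by }\kappa\\
\text{in }\{z\in\C^N:\dist(z,\Omega)<1/\kappa\}\end{array}&&\text{\bf (analyticity)}.\tag{\bf H.2}\label{H2}
\end{align}

\begin{Theorem}\label{t:main}
Let \eqref{H1}, \eqref{H2} hold, $K\subset\Omega$ be a nonempty compact set, $u$ be a nonconstant solution to \eqref{eq:u}, and $\Lambda\geq1$. Suppose that either
\begin{itemize}
\item[\rm(i)] $\sup_\Omega|u|\leq e^\Lambda\sup_K|u|$ and $\Sigma=\mathcal S(u)\cap K$, or
\item[\rm(ii)] $q\equiv0$, $\sup_\Omega|\nabla u|\leq e^\Lambda\sup_K|\nabla u|$ and $\Sigma=\mathcal C(u)\cap K$.
\end{itemize}
Then, with a constant $C$ depending only on $N,\kappa,\Omega,K$,
\[
\Ha^{N-2}(\Sigma)\leq C\Lambda^2
\]
and
\begin{equation}\label{eq:volume}
\big|\{x\in\R^N:\dist(x,\Sigma)<r\}\big|\leq C\Lambda^2r^2\quad\text{for all }r\in(0,1].
\end{equation}
\end{Theorem}

In combination with the monotonicity formula, Theorem \ref{t:main} yields \eqref{eq:lin}.

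\begin{Corollary}\label{c:harm}
Let $u\in H^1(B_1)$ be a nonconstant harmonic function. Then, with $C=C(N)$,
\[
\Ha^{N-2}(\mathcal S(u)\cap B_{1/2})\leq C\,\mathcal N_u(1)^2,\qquad
\Ha^{N-2}(\mathcal C(u)\cap B_{1/2})\leq C\,\mathcal N_{u-u(0)}(1)^2 .
\]
\end{Corollary}

The next statement is the codimension two analogue of the upper bound of \cite{DF}. It is sharp on the standard flat torus.

\begin{Corollary}\label{c:eig}
Let $\mathcal M$ be a closed connected real analytic Riemannian manifold of dimension $n\geq2$. There exists $C=C(\mathcal M)$ such that, if $-\Delta\psi=\lambda\psi$ with $\lambda>0$ and $\psi\not\equiv0$, then $\Ha^{n-2}(\mathcal S(\psi))\leq C\lambda$.
\end{Corollary}

Let us return to $\mathcal L_{\A,a}$. Suppose that $\A:\SN\to\R^N$ and $a:\SN\to\R$ are real analytic, that $\A(\theta)\cdot\theta=0$, and that the first eigenvalue of $(-i\nabla_{\SN}+\A)^2-a$ is larger than $-(N-2)^2/4$. Let $h$ be such that, for some $\e>0$, the functions $t^{2-\e}h(t\,\cdot)$, $0<t<\frac12$, are holomorphic and uniformly bounded in a fixed complex neighborhood of $\{\frac14\leq|x|\leq2\}$. A Coulomb potential plus a constant is an example. Then $h$ and $x\cdot\nabla h$ belong to $L^s(B_1)$ for some $s>N/2$. By \cite[Theorem 1.1]{FFTnote}, the Almgren type frequency of a nontrivial weak $H^1(B_1,\C)$-solution to $\mathcal L_{\A,a}u=hu$ has a finite limit $\gamma$ at the origin, and
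\begin{equation}\label{eq:FFT}
t^{-\gamma}u(t\theta)\to\psi(\theta)\not\equiv0\quad\text{uniformly on }\SN\text{ as }t\to0^+.
\end{equation}

\begin{Corollary}\label{c:pole}
Under the above assumptions on $\A,a,h$, there exists $C$ such that every nontrivial weak $H^1(B_1,\C)$-solution to $\mathcal L_{\A,a}u=hu$ satisfies
\[
\limsup_{r\to0^+}\ r^{2-N}\,\Ha^{N-2}\big(\mathcal S(u)\cap B_r\setminus\{0\}\big)\leq C(1+\gamma^2).
\]
\end{Corollary}

Let us describe the proof when $u$ is harmonic. In the plane, $\log|\nabla u|$ is subharmonic and its Laplacian counts the critical points. This fact is the basis of Dong's method \cite{Dong}. For $N\geq3$ subharmonicity fails, see \cite{SW}. Our starting point is that the failure is controlled by the \emph{third} singular value of the Hessian: if $s_1\geq s_2\geq\dots$ are the singular values of $D^2u/|\nabla u|$, then
\[
\Delta\log|\nabla u|\geq-Cs_1s_3 .
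\]
In general $s_1\notin L^2$. We prove however that $\|s_1\|_{L^p}\leq C_p\Lambda$ for every $p<2$ and that $\|s_3\|_{L^p}\leq C\Lambda$ for some $p>2$. Hence $\Delta\log|\nabla u|$ is a measure of mass at most $C\Lambda^2$. Both integrability estimates come from a good-$\lambda$ inequality in the sense of Burkholder and Gundy \cite{BG}. The stopping balls are chosen by a plurisubharmonic envelope of $\log|\nabla u|$. In each of them, either the envelope has large Monge--Amp\`ere mass, or the complexified gradient has few zeros along certain real directions.

Analyticity is used in an essential way, and we do not settle the conjecture for coefficients which are only smooth.

\section{Proof of Theorem \ref{t:main}}

We denote by $B_r(x)$ and $\B_r(x)$ the balls of $\R^N$ and $\C^N$, omitting the center if it is the origin, and by $\sigma_1\geq\sigma_2\geq\dots$ the singular values of a linear map. We set $R_0=2\sqrt N+3$. The first lemma collects all the information that will be needed about the equation.

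\begin{Lemma}\label{l:F}
Under the assumptions of Theorem \ref{t:main}, there exist $d>0$ and $\Gamma\geq2$, depending only on $N,\kappa,\Omega,K$, with the following property. Let $x_0\in K$, $P(x)=g(x_0+dx)^{1/2}$, and $L_0=\sum(P^2)_{jl}\partial_j\partial_l$. Let $F(x)$ be a suitable positive constant multiple of
\[
(g^{1/2}\nabla u,\,u)(x_0+dx)\ \text{ in case {\rm(i)}},\qquad (g^{1/2}\nabla u)(x_0+dx)\ \text{ in case {\rm(ii)}},
\]
regarded as a map into $\R^M$, $M\leq2N+2$, by separating real and imaginary parts. Then $P\geq\Gamma^{-1}$ in $B_3$, $\|P\|_{C^2(B_3)}\leq\Gamma$, and $F$ extends to a holomorphic map $\B_{R_0+4}\to\C^M$. Moreover, letting $\varphi=\log|F|$,
\begin{gather}
\varphi\leq0\ \text{ in }\B_{R_0+4},\qquad\|\varphi\|_{L^1(\B_{R_0+4})}\leq\Gamma\Lambda,\label{F1}\\
\sup_{\B_t(x)}|F|\leq\Gamma\sup_{B_{\Gamma t}(x)}|F|\quad\text{for all }x\in B_2,\ 0<t\leq1/\Gamma,\label{F2}\\
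|L_0F|\leq\Gamma(|DF|+|F|)\quad\text{in }B_3,\label{F3}\\
\sigma_1(DF\,P)-\sigma_2(DF\,P)\leq\Gamma\big(\sigma_3(DF\,P)+|F|\big)\quad\text{in }B_3.\label{F4}
\end{gather}
\end{Lemma}

\begin{pf}
We use the interior analyticity estimate for elliptic systems (\cite{MN}, see also \cite[Section 4.1]{LM2}). Suppose that $W$ solves
\begin{equation}\label{eq:system}
\sum g_{jl}\partial_j\partial_lW+\sum Y_j\partial_jW+Y_0W=0
\end{equation}
in $B_1$, where $g$ is elliptic and $g_{jl}$ and the matrices $Y_j$ are holomorphic and bounded in $\B_1$. Then $W$ extends holomorphically to $\B_{1/C}$ and is bounded there by $C\sup_{B_1}|W|$. The constant depends only on the dimensions, the ellipticity constant, and the bounds on the coefficients.

By differentiating \eqref{eq:u}, we see that $(\nabla u,u)$ in case (i), and $\nabla u$ in case (ii), solve a system of the form \eqref{eq:system}. The matrices $g^{\pm1/2}$ are holomorphic and bounded in a complex neighborhood of $\Omega$ of controlled width. Therefore $F$ also solves such a system. This gives \eqref{F3} and, after dilation, \eqref{F2}.

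Let $\Omega'\Subset\Omega$ be a connected open set containing $K$. Before dilation and normalization, $F$ extends to a fixed connected complex neighborhood of $\Omega'$, where it is bounded by $C\sup_\Omega|u|$ in case (i) and by $C\sup_\Omega|\nabla u|$ in case (ii). We divide by this bound. Then $\log|F|$ is subharmonic and nonpositive, and its maximum on $K$ is at least $-C\Lambda$. By the sub-mean value inequality along chains of balls, its $L^1$ norm on compact subsets is at most $C\Lambda$. This proves \eqref{F1} if $d$ is small.

It is enough to prove \eqref{F4} before dilation and normalization. The matrix $S=g^{1/2}D^2u\,g^{1/2}$ is symmetric, and its trace is $O(|F|)$ by \eqref{eq:u}. The singular values $\sigma_j$ of the real linear map $S:\R^N\to\C^N$ differ from those of $DF\,g^{1/2}$ by $O(|F|)$. We write $S$ in a real orthonormal basis such that $|Se_j|=\sigma_j$. For $j\geq3$ we have $|S_{1j}|,|S_{jj}|\leq\sigma_3$, so that $S_{11}=-S_{22}+O(\sigma_3+|F|)$. Hence
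\[
\sigma_1\leq\big(|S_{22}|^2+|S_{12}|^2\big)^{1/2}+C(\sigma_3+|F|)\leq\sigma_2+C(\sigma_3+|F|),
\]
which gives \eqref{F4}.
\end{pf}

From now on $F$ is as in Lemma \ref{l:F}. Unless otherwise stated, $C$ and $c$ denote positive constants depending only on $N$ and $\Gamma$. We let $Z$ be the real zero set of $F$, which has measure zero, and outside $Z$ we define
\[
s_k=\frac{\sigma_k(DF)}{|F|},\qquad E_k(t,R)=\{x\in B_R\setminus Z:s_k(x)>t\Lambda\}.
\]
The function $\varphi$ satisfies the following Bochner type inequality.

\begin{Proposition}\label{p:bochner}
In $B_3\setminus Z$ there holds
\[
s_1\leq C(1+s_2)\qquad\text{and}\qquad L_0\varphi\geq-f,\quad\text{where }f=C(1+s_1)(1+s_3).
\]
\end{Proposition}

\begin{pf}
Let $T=DF\,P$. The singular values of $T$ and $DF$ are comparable, so the first inequality follows from \eqref{F4}. A direct calculation and \eqref{F3} give
\[
L_0\varphi=\frac{\sum_j\sigma_j(T)^2}{|F|^2}-2\,\frac{|T^tF|^2}{|F|^4}+\frac{F\cdot L_0F}{|F|^2}
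\geq\frac{\sigma_2(T)^2-\sigma_1(T)^2}{|F|^2}-C(1+s_1).
\]
By \eqref{F4}, $\sigma_1(T)^2-\sigma_2(T)^2\leq2\Gamma\sigma_1(T)(\sigma_3(T)+|F|)$, and the conclusion follows.
\end{pf}

Our main task is to show that $\|f\|_{L^1(B_1)}\leq C\Lambda^2$. We begin with three lemmas based on potential theory in one variable. Let $D,D'\subset\C$ be the discs centered at $0$ of radii $2$ and $7/4$, and let $I=[-1,1]$. If $w\in L^1(D)$ is subharmonic and $\mu_w=\frac1{2\pi}\Delta w$, then in $D'$ we have the Riesz decomposition
\begin{equation}\label{eq:riesz}
\begin{gathered}
w(z)=w_0(z)+\int_{D'}\log|z-\zeta|\,d\mu_w(\zeta),\\
\mu_w(D')+\sup_{|z|\leq3/2}\big(|w_0|+|\nabla w_0|\big)\leq C\|w\|_{L^1(D)},
\end{gathered}
\end{equation}
with $w_0$ harmonic. The first lemma allows us to restrict plurisubharmonic functions to the real space. Estimates of this kind are known in greater generality, see \cite{Vu}.

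\begin{Lemma}\label{l:trace}
Let $1\leq n\leq N$ and let $v,v_1,v_2\in L^1(D^n)$ be plurisubharmonic.
\begin{itemize}
\item[\rm(a)] Letting $V(x')=\|v(\cdot,x')\|_{L^1(D)}$, there holds
\[
\|v\|_{L^4(I^n)}\leq C\|V\|_{L^4(I^{n-1})}\leq C\|v\|_{L^1(D^n)}.
\]
\item[\rm(b)] If $\|v_1\|_{L^1(D^n)},\|v_2\|_{L^1(D^n)}\leq1$, then $\|v_1-v_2\|_{L^1(I^n)}\leq C\|v_1-v_2\|_{L^1(D^n)}^{2^{-n}}$.
\end{itemize}
\end{Lemma}

\begin{pf}
The first inequality in (a) follows from \eqref{eq:riesz}. The second one follows by induction on $n$, since by Minkowski's inequality $\|V\|_{L^4(I^{n-1})}$ is at most the integral over $z_1\in D$ of $\|v(z_1,\cdot)\|_{L^4(I^{n-1})}$.

To prove (b), let $w^\delta$ denote the average of $w$ over discs of radius $\delta\leq1/4$. Then $\|w^\delta\|_{L^1(I)}\leq\delta^{-1}\|w\|_{L^1(D)}$. If $w$ is subharmonic, we also have
\[
0\leq w^\delta(t)-w(t)\leq\int_{D'}\log^+\frac{\delta}{|t-\zeta|}\,d\mu_w(\zeta),\qquad t\in I,
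\]
so that $\|w^\delta-w\|_{L^1(I)}\leq C\delta\|w\|_{L^1(D)}$. Let $J_j$ be the norm of $v_1-v_2$ in $L^1(I^j\times D^{n-j})$. By (a) and Fubini's theorem, $v_1$ and $v_2$ are bounded in this space. Applying the two inequalities above in the variable $z_{j+1}$, we obtain $J_{j+1}\leq C(\delta^{-1}J_j+\delta)$ for all $\delta\leq1/4$. Hence $J_{j+1}\leq CJ_j^{1/2}$, and (b) follows.
\end{pf}

The second lemma bounds the logarithmic derivative of a vector valued function.

\begin{Lemma}\label{l:logder}
Let $G:D\to\C^M$ be holomorphic, with $w=\log|G|\in L^1(D)$. If $\sigma\geq C(1+\|w\|_{L^1(D)})$, then
\[
\big|\{t\in I:|G'(t)|>\sigma|G(t)|\}\big|\leq C\,\mu_w(D')/\sigma .
\]
\end{Lemma}

\begin{pf}
Let $\xi$ be uniformly distributed on the unit sphere of $\C^M$ and let $G_\xi=\sum_j\xi_jG_j$. At points where $G\neq0$, the random variable $\log|G_\xi|-w$ is integrable and its law does not depend on the point. Thus the expectation of $\log|G_\xi|$ is $w$ plus a constant, and the expected number of zeros of $G_\xi$ in $D'$ is $\mu_w(D')$. Moreover $\|\log|G_\xi|\|_{L^1(D)}\leq\|w\|_{L^1(D)}+C$ with probability at least $3/4$. In this event \eqref{eq:riesz} gives
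\[
\bigg|\frac{G_\xi'}{G_\xi}-Y_\xi\bigg|\leq C(1+\|w\|_{L^1(D)})\ \text{ on }I,\qquad Y_\xi(t):=\sum_{\zeta\in D',\ G_\xi(\zeta)=0}\frac1{t-\zeta},
\]
zeros being counted with multiplicity.

For fixed $t$ we have $|G_\xi(t)|\leq|G(t)|$, and $|G'_\xi(t)|\geq c|G'(t)|$ with probability at least $1/2$. Therefore, if $|G'(t)|>\sigma|G(t)|>0$, then $|Y_\xi(t)|>c\sigma/2$ with probability at least $1/4$.

On the real line, the imaginary part of $(t-\zeta)^{-1}$ is a multiple of a Poisson kernel, and the real part is a multiple of its Hilbert transform (of the transform of a Dirac mass if $\zeta$ is real). By the weak $(1,1)$ inequality, $|\{|Y_\xi|>c\sigma/2\}|$ is at most $C/\sigma$ times the number of zeros. Taking expectations and using Fubini's theorem concludes the proof.
\end{pf}

The third lemma goes in the opposite direction: such functions cannot oscillate unless their derivative is large on a set of definite measure.

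\begin{Lemma}\label{l:osc}
For every $T\geq1$ there exists $\eta=\eta(T)>0$ with the following property. Let $G:D\to\C^M$ be holomorphic, $m>0$, and $w=m^{-1}\log|G|$. Suppose that $\|w\|_{L^1(D)}\leq T$ and that $w\leq w(0)-\frac13$ on an interval $J\subset I$ with $|J|\geq1/T$. Then
\[
\big|\{t\in(-\tfrac32,\tfrac32):|w'(t)|>\eta\}\big|\geq\eta .
\]
\end{Lemma}

\begin{pf}
In this proof constants depend on $T$. We move the mass in \eqref{eq:riesz} to the lower half-plane, setting $\zeta^-=\Re\zeta-i|\Im\zeta|$ and
\[
W(z)=w_0(z)+\int_{D'}\log|z-\zeta^-|\,d\mu_w(\zeta),\qquad z=t+iy,\quad|z|<\tfrac32,\quad y>0.
\]
The function $W$ is harmonic, and $W(t+iy)\to w(t)$ as $y\to0^+$ by monotone convergence. If $G(t)\neq0$, then $\mu_w$ has bounded density near $t$, and $W_t(t+iy)\to w'(t)$ by dominated convergence. Differentiating in $y$ we find
\begin{equation}\label{eq:Wy}
W_y\geq-C_1,\qquad\int_I|W_y(t+iy)|\,dt\leq C_1\quad\text{for }0<y\leq\tfrac14 .
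\end{equation}
The function $\Xi=C_1+1+W_y+iW_t$ is holomorphic and $\Re\,\Xi\geq1$. Hence $\arg\Xi$ is a bounded harmonic function in the half-disc, whose boundary values on the diameter are at most $|w'|$ in modulus.

Suppose that the conclusion fails for a small $\eta$, and let $\delta=\sqrt\eta$. By the Poisson representation in the half-disc,
\[
|\arg\Xi(t+i\delta)|\leq\eta+C\eta/\delta+C\delta\leq C\delta\quad\text{for all }t\in I.
\]
Together with \eqref{eq:Wy}, this yields
\[
\int_I|W_t(t+i\delta)|\,dt\leq C\delta\int_I\Re\,\Xi(t+i\delta)\,dt\leq C\delta .
\]
Thus $W(t+i\delta)\geq W(i\delta)-C\delta\geq w(0)-C\delta$ for all $t\in I$. On the other hand, \eqref{eq:Wy} gives $\int_JW(t+i\delta)\,dt\leq|J|(w(0)-\frac13)+C_1\delta$. Therefore $|J|\leq C\delta$, which is a contradiction if $\eta$ is small.
\end{pf}

We now construct the envelope. We fix a radial probability density $\omega\in C_{\rm c}^\infty(\B_{R_0-1})$ which is positive on $\overline{\B}_{R_0-2}$, and we set
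\[
\varphi_r(z)=\int_{\C^N}\varphi(z+r\zeta)\,\omega(\zeta)\,d\zeta .
\]
Since $\varphi$ is plurisubharmonic, so is $\varphi_r$. Moreover $\varphi_r\geq\varphi$, and $\varphi_r(z)$ is a nondecreasing convex function of $\log r$. Let $\ell_0=10\log\Gamma$, and let $\tau_0$ be a sufficiently large constant depending on $N$ and $\Gamma$. Given parameters
\[
\tau\geq\tau_0,\qquad\ell_0\leq\ell\leq\log\tau,\qquad\lambda=\tau\Lambda,
\]
we define
\begin{equation}\label{eq:Phi}
\Phi(z)=\max\big\{\varphi_r(z+r\xi)-\lambda r:\ \ell/\lambda\leq r\leq1,\ \xi\in\overline\B_1\big\},\qquad z\in\B_4 .
\end{equation}
The constants below do not depend on $\tau$ or $\ell$.

\begin{Lemma}\label{l:Phi}
The function $\Phi$ is plurisubharmonic and $\lambda$-Lipschitz, and it satisfies $-C\Lambda\log\tau\leq\Phi\leq0$. Every maximizing radius in \eqref{eq:Phi} is at most $C\tau^{-1}\log\tau$.
\end{Lemma}

\begin{pf}
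The function $\Phi$ is continuous and is a supremum of plurisubharmonic functions, hence it is plurisubharmonic. By \eqref{F1}, $\varphi_1\leq0$ and $\varphi_{1/e}\geq-C\Lambda$ in $\B_4$. Convexity gives $\varphi_r\geq C\Lambda\log r$ for $r\leq1/e$. Choosing $r=\ell/\tau$ and $\xi=0$, we obtain the lower bound for $\Phi$. Since $\varphi\leq0$, a maximizing radius satisfies $\lambda r\leq-\Phi(z)$. This proves the last assertion, and in particular $r\leq1/2$.

Let $(r,\xi)$ be a maximizer at $z$ and let $|z'-z|\leq1/2$. The point $z+r\xi$ is admissible at $z'$ with the radius $r+|z'-z|$. By monotonicity in the radius, $\Phi(z')\geq\Phi(z)-\lambda|z'-z|$.
\end{pf}

For each $x\in B_2$ we fix a maximizer $(r_x,\xi_x)$ and we consider the blow-up
\[
m_x=\lambda r_x\geq\ell,\qquad G_x(z)=e^{-\Phi(x)}F(x+r_xz),\qquad v_x=\frac{\log|G_x|}{m_x}.
\]
We drop the subscript $x$ when no confusion can arise. Testing \eqref{eq:Phi} with the radius $\max\{r|z|,\ell/\lambda\}$, and using the choice of $(r,\xi)$, we obtain
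\begin{equation}\label{eq:v}
v(z)\leq\max\{|z|,\ell/m\}\ \text{ for }|z|\leq1/r,\qquad\int_{\C^N}v(\xi+\zeta)\,\omega(\zeta)\,d\zeta=1 .
\end{equation}
In particular $v\geq1$ at some point of $\B_{R_0}$. The sub-mean value inequality at that point gives
\begin{equation}\label{eq:vL1}
\|v\|_{L^1(\B_{2R_0})}\leq C .
\end{equation}

Let $H_x$ be the matrix whose entries are the integrals over $\B_{2\sqrt N}$ of the measures $\partial^2v_x/\partial z_j\partial\bar z_l$. It is Hermitian and nonnegative, and it is bounded by \eqref{eq:vL1}. It is also real, because $v_x(\bar z)=v_x(z)$. We denote its eigenvalues by $\nu_1(x)\geq\dots\geq\nu_N(x)$.

We say that a set $X\subset B_2$ is \emph{separated} if the balls $B_{r_x/5}(x)$, $x\in X$, are disjoint. The corresponding complex balls are then disjoint as well. By Vitali's lemma, every $U\subset B_2$ contains a finite separated set $X$ such that $U\subset\bigcup_{x\in X}B_{r_x}(x)$.

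\begin{Lemma}\label{l:stop}
Let $R\leq2$ and let $X\subset B_R$ be separated. Suppose that, for each $x\in X$, either $m_x\geq2\ell$, or $\ell=\ell_0$ and $\varphi(x)<\Phi(x)$. Then
\[
\sum_{x\in X}r_x^N\leq C\,\big|E_1\big(c\tau,\,R+C\tau^{-1}\log\tau\big)\big| .
\]
\end{Lemma}

\begin{pf}
Let $x\in X$. We first observe that $v\leq1/2$ on $B_{c_0}$ for some constant $c_0\in(0,\frac12]$. If $m\geq2\ell$, this is contained in \eqref{eq:v}. Otherwise $|G|\leq e^{2\ell_0}$ on $\B_1$ and $|G(0)|<1$, so that $|G|\leq2\leq e^{m/2}$ on $\B_{c_0}$ by Cauchy's estimates. On the other hand, by \eqref{F2} there is a real point $y$ such that $|y|\leq\Gamma R_0$ and
\[
v(y)\geq1-\frac{\log\Gamma}m\geq\frac9{10}.
\]

Let $R_1=\Gamma R_0+1$. The directions $\theta\in\SN$ for which the line $y+\R\theta$ meets $B_{c_0/2}$ form a set of measure at least $c$. For such a direction, the function $w(z)=v(y+R_1z\theta)$ is bounded above in $D$ by \eqref{eq:v}, and $w(0)\geq9/10$. Hence $\|w\|_{L^1(D)}\leq C$. Moreover $w\leq1/2$ on a subinterval of $I$ of length $c_0/R_1$. By Lemma \ref{l:osc} and integration in polar coordinates about $y$, the real gradient of $v$ exceeds $c$ in modulus on a subset of $B_{3R_1}$ of measure at least $c$.

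Since $|\nabla v|\leq\lambda^{-1}s_1(x+r\,\cdot)$, the set $E=E_1(c\tau,R+C\tau^{-1}\log\tau)$ satisfies $|E\cap B_{3R_1r}(x)|\geq cr^N$. Therefore the Hardy--Littlewood maximal function of the indicator function of $E$ is larger than $c$ on $B_{r/5}(x)$. The weak $(1,1)$ inequality gives the conclusion.
\end{pf}

The balls in which $H_x$ has $k$ large eigenvalues are counted by the Monge--Amp\`ere mass of $\Phi$ on $k$-dimensional slices. The following lemma is our substitute for B\'ezout's theorem.

\begin{Lemma}\label{l:nondeg}
There exists $b=b(N)\geq1$ such that, if $k\in\{2,3\}$, $0<\e\leq1$, and $X$ is a separated set on which $\nu_k>\e$, then
\[
\sum_{x\in X}r_x^N\leq C\e^{-b}\Big(\frac{\log\tau}\tau\Big)^{\!k}.
\]
\end{Lemma}

\begin{pf}
We use two facts about continuous plurisubharmonic functions in $\C^k$, see \cite{BT}. The Chern--Levine--Nirenberg inequality bounds the mass of $(dd^c\Psi)^k$ on a compact set by a constant times $\sup|\Psi|^k$, the supremum being taken over a neighborhood. The comparison principle states that, if $\Psi_1\geq\Psi_2$ on the boundary of a ball, then within that ball
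\[
\int_{\{\Psi_1<\Psi_2\}}(dd^c\Psi_2)^k\leq\int_{\{\Psi_1<\Psi_2\}}(dd^c\Psi_1)^k .
\]

For each choice of $k$ coordinates we write $z=(z',z'')\in\C^k\times\C^{N-k}$ and integrate the measures $(dd^c\Phi(\cdot,x''))^k$ with respect to Lebesgue measure over \emph{real} $x''\in\R^{N-k}$. Let $\mathfrak m$ be the sum of the resulting measures over all choices. By Lemma \ref{l:Phi} and the Chern--Levine--Nirenberg inequality on each slice, $\mathfrak m(\B_3)\leq C(\Lambda\log\tau)^k$. It is therefore enough to prove that
\begin{equation}\label{eq:mass}
\mathfrak m(\B_{r_x/5}(x))\geq c\,\e^b\lambda^kr_x^N\quad\text{for all }x\in X .
\end{equation}

The function $\Psi(z)=m^{-1}(\Phi(x+rz)-\Phi(x))$ is $1$-Lipschitz. By \eqref{eq:Phi} and \eqref{eq:v},
\[
\Psi(z)\geq\Theta(z):=\int_{\C^N}v(z+\xi+\zeta)\,\omega(\zeta)\,d\zeta-1,\qquad\Psi(0)=\Theta(0)=0 .
\]
By \eqref{eq:vL1}, $\|\Theta\|_{C^3(\B_1)}\leq C$. Since $\omega(\cdot-\xi)\geq c$ on $\B_{2\sqrt N}$, the complex Hessian of $\Theta$ at $0$ is at least $cH_x$. The sum of the principal $k\times k$ minors of $H_x$ is at least $\e^k$, and $H_x$ is bounded. Hence some principal $k\times k$ submatrix has all its eigenvalues larger than $c\e^k$. Let $z'$ be the corresponding coordinates. Taylor's formula provides $\vartheta=c\e^k$, $\delta=c\vartheta\leq1/10$, and a holomorphic quadratic polynomial $Q$ with bounded coefficients and $Q(0)=0$, such that
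\[
\Psi(z',0)\geq\Re\,Q(z')+4\vartheta|z'|^2\quad\text{for }|z'|\leq\delta .
\]

We may assume $\vartheta\leq1$. For real $x''$ with $|x''|<\vartheta\delta^2$ we set
\[
\Psi_1(z')=\Psi(z',x'')-\Re\,Q(z'),\qquad\Psi_2(z')=2\vartheta\delta^2+\vartheta|z'|^2 .
\]
On $|z'|=\delta$ we have $\Psi_1\geq3\vartheta\delta^2=\Psi_2$. Since $\Psi_1(0)\leq\vartheta\delta^2$ and $\Psi_1$ is $C$-Lipschitz, we have $\Psi_1<\Psi_2$ for $|z'|<c\vartheta\delta^2$. The comparison principle yields
\[
\int_{|z'|<\delta}(dd^c\Psi(\cdot,x''))^k\geq c\,\vartheta^k(\vartheta\delta^2)^{2k}.
\]
We integrate in $x''$ and return to the original variables. This multiplies the mass by $m^kr^{N-k}=\lambda^kr^N$ and proves \eqref{eq:mass}.
\end{pf}

In the remaining balls, $s_k$ is rarely much larger than $\lambda$. We set $\alpha=2^{1-N}$.

\begin{Lemma}\label{l:deg}
Let $x\in B_2$ and $0<\e\leq1$.
\begin{itemize}
\item[\rm(a)] If, after a real rotation of the coordinates, $H_xe_1\cdot e_1\leq\e$, then
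\[
\int_{I^{N-1}}\mu_{v(\cdot,x')}(D')\,dx'\leq C\e^\alpha .
\]
\item[\rm(b)] If $\nu_k(x)\leq\e$, then for all $A\geq1$
\[
\big|\{y\in B_{r_x}(x):s_k(y)>A\lambda\}\big|\leq C(\e^\alpha+A^{-4})\,r_x^N .
\]
\end{itemize}
\end{Lemma}

\begin{pf}
(a) Let $\chi\in C_{\rm c}^\infty(D)$ satisfy $0\leq\chi\leq1$ and $\chi=1$ on $D'$. The functions
\[
v_\pm(z')=\int_Dv(\cdot,z')\,(\Delta\chi)^\pm
\]
are plurisubharmonic, and they are bounded in $L^1(D^{N-1})$ by \eqref{eq:vL1}. Whenever $v(\cdot,z')$ is integrable we have $v_+(z')-v_-(z')\geq2\pi\mu_{v(\cdot,z')}(D')\geq0$. Since $D^N\subset\B_{2\sqrt N}$, the integral of $v_+-v_-$ over $D^{N-1}$ is at most $4H_xe_1\cdot e_1\leq4\e$. The conclusion follows from Lemma \ref{l:trace}.

(b) The matrix $H_x$ has $N-k+1$ real orthonormal eigenvectors with eigenvalues at most $\e$. By the min-max principle, at a point of $B_1$ where $s_k(x+r\,\cdot)>A\lambda$ one of them, say $e_1$, satisfies
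\begin{equation}\label{eq:large}
|\partial_1G|>N^{-1/2}Am\,|G| .
\end{equation}
Let $V(x')=\|v(\cdot,x')\|_{L^1(D)}$. By Lemma \ref{l:trace}(a), the set of $x'\in I^{N-1}$ with $1+V(x')>cA$ has measure at most $CA^{-4}$. For the other $x'$, since $m\geq1$, Lemma \ref{l:logder} applies to $G(\cdot,x')$ with $\sigma=N^{-1/2}Am$. It shows that \eqref{eq:large} holds on a subset of $I\times\{x'\}$ of length at most $C\mu_{v(\cdot,x')}(D')$. We conclude by (a).
\end{pf}

We can now prove the integrability estimates announced in the introduction.

\begin{Proposition}\label{p:tails}
There exists $\eta=\eta(N)>0$ such that, for all $t\geq2$,
\begin{equation}\label{eq:tails}
|E_1(t,3/2)|\leq C\,\frac{\log^2t}{t^2},\qquad|E_3(t,1)|\leq\frac C{t^{2+\eta}} .
\end{equation}
Moreover the distribution $\mu=L_0\varphi+f$ is a nonnegative measure in $B_1$, and
\begin{equation}\label{eq:mu}
\mu(B_{1/2})\leq C\Lambda^2 .
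\end{equation}
\end{Proposition}

\begin{pf}
We take $\ell=\ell_0$. If $x\in B_2$ and $\varphi(x)\geq\Phi(x)$, then $|F|\leq e^{\ell_0}|F(x)|$ on $\B_{\ell_0/\lambda}(x)$, and Cauchy's estimate gives $s_1(x)\leq e^{\ell_0}\lambda$. Hence, for $A\geq e^{\ell_0}$ and $R\leq2$, the set $E_k(A\tau,R)$ is contained in $U=\{x\in B_R:\varphi(x)<\Phi(x)\}$.

We cover $U$ by the balls $B_{r_x}(x)$ centered on a separated subset of $U$, and we let $\e=A^{-4/\alpha}$. To the balls with $\nu_k>\e$ we apply Lemma \ref{l:nondeg}. To the others we apply Lemmas \ref{l:deg}(b) and \ref{l:stop}. With $\beta=4b/\alpha$ we obtain, for $k=2,3$ and $\tau\geq\tau_0$,
\begin{equation}\label{eq:goodlambda}
|E_k(A\tau,R)|\leq CA^\beta\Big(\frac{\log\tau}\tau\Big)^{\!k}+CA^{-4}\,\big|E_1\big(c\tau,\,R+C\tau^{-1}\log\tau\big)\big| .
\end{equation}

Let $k=2$. By Proposition \ref{p:bochner}, $E_1(CA\tau,R)\subset E_2(A\tau,R)$. We set $t=c\tau$ and fix $A$ large. Then \eqref{eq:goodlambda} provides a constant $T\geq2$, proportional to $A$, such that for all large $t$
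\[
|E_1(Tt,R)|\leq C\,\frac{\log^2t}{t^2}+\frac1{2T^2}\,\big|E_1\big(t,\,R+C_2t^{-1}\log t\big)\big| .
\]
Let $t_j=T^jt_0$, $\rho_0=2$, and $\rho_{j+1}=\rho_j-C_2t_j^{-1}\log t_j$, where the constant $t_0$ is so large that $\rho_j\geq3/2$ for all $j$. The numbers $y_j=t_j^2(\log t_j)^{-2}|E_1(t_j,\rho_j)|$ satisfy $y_0\leq C$ and $y_{j+1}\leq C+y_j/2$. They are therefore bounded, and the first estimate in \eqref{eq:tails} follows.

Next we use \eqref{eq:goodlambda} with $k=3$, $R=1$, and $A=\tau^{1/(\beta+4)}$, for large $\tau$. By the estimate just proved, $t=A\tau$ satisfies
\[
|E_3(t,1)|\leq CA^{-4}\tau^{-2}\log^3\tau\leq C\,t^{-2-\frac2{\beta+5}}\log^3t .
\]
This gives the second estimate with $\eta=1/(\beta+5)$.

Let $p=2+\eta/2$ and let $p'<2$ be the conjugate exponent. By \eqref{eq:tails} we have $\|s_1\|_{L^{p'}(B_1)}+\|s_3\|_{L^p(B_1)}\leq C\Lambda$. Hence $\|f\|_{L^1(B_1)}\leq C\Lambda^2$ by H\"older's inequality. Furthermore $\|\varphi\|_{L^1(B_1)}\leq C\Lambda$, by \eqref{F1} and Lemma \ref{l:trace}(a).

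Let $\theta_j$ be a smooth convex function which coincides with $\max\{t,-j\}$ for $|t+j|\geq1$. Then $\theta_j(\varphi)$ is smooth in $B_1$, being constant near $Z$. Since $0\leq\theta_j'\leq1$ and $\theta_j''\geq0$, Proposition \ref{p:bochner} gives $L_0\theta_j(\varphi)\geq-f$. Letting $j\to\infty$ we see that $\mu\geq0$. Testing $\mu$ with a fixed cut-off function gives \eqref{eq:mu}.
\end{pf}

It remains to show that $\mu$ has a definite mass near the zeros of $F$ which are not already accounted for by Lemmas \ref{l:stop} and \ref{l:nondeg}. To this purpose we let $\ell$ grow with $\tau$.

\begin{Lemma}\label{l:charge}
There exist constants $\delta\in(0,1)$ and $\tau_1\geq\tau_0$ with the following property. Let $\tau\geq\tau_1$, $\ell=\delta\log\tau$, and $\e=\tau^{-1/(2b)}$. If $x\in Z\cap B_{1/4}$, $m_x<2\ell$, and $\nu_3(x)\leq\e$, then
\[
\mu\big(B_{2\sqrt Nr_x}(x)\big)\geq c\,r_x^{N-2}.
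\]
\end{Lemma}

\begin{pf}
The constants in this proof do not depend on $\delta$, and $\tau_1$ is chosen large after $\delta$. We set
\[
\rho=\e^{\alpha/N},\qquad T=\frac{\log(1/\rho)}m\geq\frac\alpha{4bN\delta}.
\]
We rotate the coordinates so that $e_1,\dots,e_{N-2}$ are eigenvectors of $H_x$ with eigenvalues at most $\e$. Let $a_j$ be the average of $|v|$ over the box $Q_j=I^j\times(\rho I)^{N-j}$. Since $G(0)=0$ and $|G|\leq e^m$ on $\B_1$, the Schwarz lemma gives $|G(z)|\leq e^m|z|$. Hence
\begin{equation}\label{eq:a0}
a_0\geq T-C .
\end{equation}

We first show that this smallness of $G$ spreads along $e_1,\dots,e_{N-2}$. Let $w\leq C$ be subharmonic in the disc of radius $4$. The sub-mean value inequality on discs of radius $3$ centered on $I$ gives $\|w\|_{L^1(D)}\leq C(1+\|w\|_{L^1(I)})$. Therefore, by \eqref{eq:riesz},
\[
\frac1{2\rho}\int_{\rho I}|w|\,dt\leq C\big(1+\|w\|_{L^1(I)}\big)+C\mu_w(D')\log\frac1\rho .
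\]
For $0\leq j\leq N-3$ we apply this inequality to $v$ in the variable $z_{j+1}$. We then average over the cross-section of $Q_j$, which is a subset of $I^{N-1}$ of measure at least $\rho^{N-1}$. By Lemma \ref{l:deg}(a) and the choice of $\rho$,
\[
a_j\leq C(1+a_{j+1})+C\rho^{1-N}\e^\alpha\log\frac1\rho\leq C(1+a_{j+1}).
\]
In view of \eqref{eq:a0} we deduce that
\begin{equation}\label{eq:aN}
T\leq C(1+a_{N-2}).
\end{equation}

We now bound $a_{N-2}$ from above. Let $\pi:\R^N\to\R^2$ be a linear map which vanishes on $e_1,\dots,e_{N-2}$ and satisfies $\pi P(x)^2\pi^t={\rm Id}$. Let $\chi\in C_{\rm c}^\infty((-2,2)^N)$ be a fixed nonnegative function equal to $1$ on $I^N$. For a suitable constant $C_3$, the function
\[
\psi(y)=\chi(y)\log\frac{C_3}{|\pi y|^2+\rho^2}
\]
satisfies $0\leq\psi\leq C\log(1/\rho)$ and $\|\psi\|_{C^2}\leq C\rho^{-2}$.

Let $\widetilde L=\sum(P^2)_{jl}(x+ry)\,\partial_j\partial_l$, and let $\widetilde L^*$ be its formal adjoint. Freezing the coefficients at $y=0$ changes $\widetilde L^*\psi$ by at most $Cr\rho^{-2}$, which is bounded by Lemma \ref{l:Phi}. The terms containing derivatives of $\chi$ are bounded by $C/|\pi y|$. Consequently
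\[
-\widetilde L^*\psi=\frac{4\rho^2\chi}{(|\pi y|^2+\rho^2)^2}+\mathcal R,\qquad\|\mathcal R\|_{L^{4/3}(\R^N)}\leq C .
\]
The first term is nonnegative, and on $Q_{N-2}$ it is at least $c/|Q_{N-2}|$. On $[-2,2]^N$ the function $2\sqrt N-v$ is nonnegative by \eqref{eq:v}, and it is bounded in $L^4$ by \eqref{eq:vL1} and Lemma \ref{l:trace}(a). Since $L_0\varphi\leq\mu$, we obtain
\[
c\,a_{N-2}-C\leq\int_{\R^N}(2\sqrt N-v)(-\widetilde L^*\psi)\,dy=\langle\widetilde Lv,\psi\rangle\leq C\,T\,r^{2-N}\mu\big(B_{2\sqrt Nr}(x)\big).
\]
Together with \eqref{eq:aN} this gives
\[
T\leq C_4+C_4\,T\,r^{2-N}\mu\big(B_{2\sqrt Nr}(x)\big).
\]
The conclusion follows by choosing $\delta$ so small that $T\geq2C_4$.
\end{pf}

\begin{pfn}{Theorem \ref{t:main}}
Let $\tau,\ell,\e$ be as in Lemma \ref{l:charge} and let
\[
r_*=\frac\ell\lambda=\frac{\delta\log\tau}{\tau\Lambda}.
\]
We cover $Z\cap B_{1/4}$ by the balls $B_{r_x}(x)$, $x\in X$, where $X\subset Z\cap B_{1/4}$ is separated. Since $r_x\geq r_*$, the $r_*$-neighborhood of $Z\cap B_{1/4}$ has volume at most $C\sum_{x\in X}r_x^N$. We divide $X$ into three parts.

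The points with $m_x\geq2\ell$ contribute at most $C\tau^{-2}\log^2\tau$ to this sum, by Lemma \ref{l:stop} and \eqref{eq:tails}.

The points with $\nu_3(x)>\e$ contribute at most $C\tau^{-5/2}\log^3\tau\leq C\tau^{-2}\log^2\tau$, by Lemma \ref{l:nondeg}.

The remaining points satisfy $r_*\leq r_x<2r_*$, so the balls $B_{2\sqrt Nr_x}(x)$ lie in $B_{1/2}$ and have bounded overlap. By Lemma \ref{l:charge} and \eqref{eq:mu}, these points contribute at most $Cr_*^2\,\mu(B_{1/2})\leq C\Lambda^2r_*^2$.

Since $\tau^{-1}\log\tau=\Lambda r_*/\delta$, we conclude that
\[
\big|\{y\in\R^N:\dist(y,Z\cap B_{1/4})<r_*\}\big|\leq C\Lambda^2r_*^2 .
\]
As $\tau$ varies in $[\tau_1,+\infty)$, the radius $r_*$ takes all the values in an interval $(0,c/\Lambda]$.

The set $x_0+d\,(Z\cap B_{1/4})$ is the part of $\mathcal S(u)$ in case (i), and of $\mathcal C(u)$ in case (ii), which lies in $B_{d/4}(x_0)$. Covering $K$ by finitely many such balls, we obtain \eqref{eq:volume} for $r\leq cd/\Lambda$. For the other $r\leq1$ the estimate is trivial, because $K$ is bounded.

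Finally, by \eqref{eq:volume}, a maximal subset of $\Sigma$ with mutual distances at least $2r$ has at most $C\Lambda^2r^{2-N}$ points. The balls of radius $2r$ centered at these points cover $\Sigma$. Letting $r\to0^+$ we obtain $\Ha^{N-2}(\Sigma)\leq C\Lambda^2$.
\end{pfn}

\begin{pfn}{Corollary \ref{c:harm}}
Let $H(r)=r^{1-N}\int_{\partial B_r}|u|^2\,dS$ and $\mathcal N=\mathcal N_u(1)$. Since $rH'(r)=2\mathcal N_u(r)H(r)$, the monotonicity formula gives
\[
\sup_{B_{3/4}}\big(|u|^2+|\nabla u|^2\big)\leq CH(1)\leq C4^{\mathcal N}H(1/2)\leq C4^{\mathcal N}\sup_{B_{1/2}}|u|^2 .
\]
Theorem \ref{t:main}(i), with $\Omega=B_{3/4}$ and $K=\overline B_{1/2}$, gives the bound $C(1+\mathcal N)^2$ for the singular set. Expansion in spherical harmonics shows that $|u(0)|^2\geq c(1-\mathcal N)H(1)$ and that $|u-u(0)|^2\leq C\mathcal NH(1)$ in $B_{1/2}$. Hence $u$ has no zeros in $B_{1/2}$ if $\mathcal N$ is small, and the first estimate follows.

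For the second estimate we may assume that $u(0)=0$. Then $\mathcal N\geq1$ and $\sup_{B_{1/2}}|u|\leq\sup_{B_{1/2}}|\nabla u|$, so that Theorem \ref{t:main}(ii) applies with $\Lambda=C\mathcal N$.
\end{pfn}

\begin{pfn}{Corollary \ref{c:eig}}
The function $u(x,t)=\psi(x)e^{\sqrt\lambda\,t}$ is harmonic on $\mathcal M\times\R$, and $\mathcal S(u)=\mathcal S(\psi)\times\R$. By \cite{DF}, for each fixed ball $B\subset\mathcal M$ there holds $\sup_{\mathcal M}|\psi|\leq e^{C\sqrt\lambda}\sup_B|\psi|$, with $C$ independent of $\psi$ and $\lambda$. We apply Theorem \ref{t:main}(i) in finitely many analytic charts covering $\mathcal M\times[0,1]$, with $N=n+1$ and $\Lambda=C\sqrt\lambda$. For small $r$, the $r$-neighborhood of $\mathcal S(\psi)$ then has volume at most $C\lambda r^2$. The bound on the Hausdorff measure follows as above.
\end{pfn}

\begin{pfn}{Corollary \ref{c:pole}}
Let $\Omega=\{\frac14<|x|<2\}$ and $K=\{\frac12\leq|x|\leq1\}$. The functions $u_t=t^{-\gamma}u(t\,\cdot)$ solve in $\Omega$ equations of the form \eqref{eq:u}, with $\kappa$ independent of $t$ and $u$. By \eqref{eq:FFT}, they converge uniformly in $\Omega$ to $|x|^\gamma\psi(x/|x|)$ as $t\to0^+$. Hence $\sup_\Omega|u_t|\leq2^{1+|\gamma|}\sup_K|u_t|$ for small $t$. Theorem \ref{t:main}(i), which holds trivially for nonzero constants, gives
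\[
\Ha^{N-2}\big(\mathcal S(u)\cap\{t/2\leq|x|\leq t\}\big)\leq C(1+\gamma^2)\,t^{N-2}.
\]
Since $N\geq3$, summing over $t=2^{-j}r$, $j\geq0$, completes the proof.
\end{pfn}

\end{document}
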